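\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{CorThm}[Thm]{Corollary}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Theo}[Lem]{Theorem}
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mass}{Mass}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Zero estimates for stable manifolds]{Polynomial zero estimates for stable manifolds of algebraic dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

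\begin{abstract}
The number of zeroes of a polynomial of degree $d$ on a compact piece of a transcendental analytic curve can grow faster than every power of $d$. Polynomial bounds are known under assumptions on the growth of the curve, on its Taylor coefficients, or on a differential equation that it satisfies.

We prove a polynomial bound for every analytic curve or manifold that is contracted to a point by an algebraic map or correspondence. This covers stable manifolds of polynomial automorphisms, linearizing coordinates of rational maps, and solutions of nonlinear Mahler and $q$-difference equations. The coefficients may be arbitrary complex numbers, and nothing is assumed about invariant subvarieties. For plane curves the bound is $O(d^2)$, which is optimal. We deduce doubling inequalities and polylogarithmic bounds for algebraic points.
\end{abstract}

\maketitle

\section{Introduction}

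Let $S$ be a connected complex manifold of dimension $m\ge1$ and let $f=(f_1,\dots,f_N)$ be meromorphic functions on $S$ whose differentials span the cotangent space at a generic point. Write $\kappa\ge m$ for the transcendence degree of $\CC(f)$ over $\CC$. We consider tuples satisfying a functional equation of the following kind.

\begin{Def}[self-similarity]\label{def:ss}
The tuple $f$ is \emph{self-similar} if there is a holomorphic map $\phi:S\to S$, with Jacobian not identically zero, such that:
\begin{enumerate}
\item The iterates of $\phi$ converge, uniformly on compact sets, to a point $p\in S$ at which $f$ is holomorphic.
\item Every $f_i\circ\phi$ is algebraic over $\CC(f)$.
\end{enumerate}
\end{Def}

\begin{Rem}
The following tuples are self-similar.
\begin{itemize}
\item The coordinate functions on the stable or unstable manifold of a hyperbolic fixed point of a polynomial automorphism of $\CC^N$.
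\item The pair $(z,g)$, where $g$ is a Koenigs, B\"ottcher or Poincar\'e function of a rational map $F$ at a finite fixed point. These satisfy $g\circ F=\lambda g$, $g\circ F=g^q$ and $g(\lambda z)=F(g(z))$ respectively.
\item The tuple $(z,g,g\circ\phi,\dots,g\circ\phi^{k-1})$, where $g$ is holomorphic near $0$ and $g\circ\phi^k$ is algebraic over the listed functions. Here $\phi(z)=z^q$ with $q\ge2$ (Mahler equations), or $\phi(z)=qz$ with $0<|q|<1$ ($q$-difference equations).
\end{itemize}
\end{Rem}

Fix a Hermitian metric on $S$. For a compact $K\subset S$, denote by $Z_K(d)$ the supremum of the volume in $K$ of the zero divisor of $P\circ f$, over all $P\in\CC[x_1,\dots,x_N]$ with $\deg P\le d$ and $P\circ f\not\equiv0$. When $m=1$ this is the maximal number of zeroes in $K$, with multiplicities. For general $f$ the growth of $Z_K(d)$ need not be polynomial, and the problem is to decide for which natural classes it is; see \cite{CY} for its history. Extending a result of Tijdeman \cite{Tij} on $e^z$, Coman and Poletsky obtained the following.

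\begin{Theo}[\cite{CP}]\label{thm:CP}
Let $g$ be entire and put $\mu(r)=\ln^+\max_{|z|=r}|g|$. Suppose that $A_1\mu(r)\le\mu(kr)\le A_2\mu(r)$ for some $A_1,A_2,k>1$ and all large $r$. Then $f=(z,g)$ satisfies $Z_K(d)=O(d^2)$.
\end{Theo}

This applies to Poincar\'e functions of polynomials. Brudnyi \cite{Bru08,Bru16} treats certain entire maps of higher dimension, also under growth conditions. Comte and Yomdin \cite{CY} obtain a polynomial bound for $(z,g)$ when $g$ has rational Taylor coefficients with moderate denominators and satisfies a polynomial multiplicity estimate. For various Mahler equations such estimates, at the fixed point, are available \cite{Nis,Zor}. For trajectories of vector fields over number fields, polynomial bounds are proved in \cite{Bin} and \cite{BS} under hypotheses on the invariant varieties. The bound in \cite{BS} also involves the height of $P$.

As far as we know, no polynomial bound was available for general self-similar curves, for instance for arbitrary Koenigs functions or for stable curves of polynomial automorphisms of $\CC^3$. We settle the problem for all self-similar tuples.

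\begin{Thm}[see \S\ref{sec:cors}]\label{thm:A}
Let $f$ be self-similar and let $K\subset S$ be compact. There is a constant $C$ such that for all $d\ge1$,
\[
 Z_K(d)\le C\cdot d^{\,2^{\kappa-m}}.
\]
\end{Thm}

For $m=1$, linear algebra produces a polynomial of degree at most $d$ with a zero of order at least $\binom{d+\kappa}{\kappa}-1$ at $p$. Theorem~\ref{thm:A} is therefore optimal for transcendental plane curves, such as the stable curves of H\'enon maps. For curves with $\kappa\ge3$ we do not determine the optimal exponent, which lies between $\kappa$ and $2^{\kappa-1}$.

We record two consequences. The first is a doubling inequality.

\begin{CorThm}[see \S\ref{sec:cors}]\label{cor:B}
Let $f$ be self-similar and holomorphic, let $K\subset S$ be compact and let $U\subset S$ be nonempty and open. There is a constant $C$ such that every polynomial $P$ of degree $d\ge1$ satisfies
\[
 \max_K|P\circ f|\le\exp\bigl(C\cdot d^{\,2^{\kappa-m}}\bigr)\cdot\sup_U|P\circ f|.
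\]
\end{CorThm}

The second is a polylogarithmic count of algebraic points. Counts of this type for functions built from B\"ottcher coordinates were obtained by Boxall, Jones and Schmidt \cite{BJS}, using decay towards the boundary.

\begin{CorThm}[see \S\ref{sec:cors}]\label{cor:C}
Let $m=1$ and let $f$ be self-similar. Suppose that $f_1,f_2$ are algebraically independent and have no poles in the compact set $K$. There is a constant $C$ such that, for $k\ge1$ and $H\ge3$, at most
\[
 C\cdot(k^2\ln H)^{2^{\kappa-1}}
\]
points $z\in K$ have $[\QQ(f_1(z),f_2(z)):\QQ]\le k$ with both values of multiplicative height at most $H$.
\end{CorThm}

\subsection*{AI Disclosure}
The mathematics and the text of this paper were produced by an AI system.

\section{Preliminaries}

\subsection{Plurisubharmonic functions and the Bernstein index}

Let $B_s\subset\CC^m$ be the open ball of radius $s$ about $0$. Put $dd^c=\frac i\pi\partial\bar\partial$ and $\omega=dd^c|z|^2$. For a plurisubharmonic (psh) function $u$ and a Borel set $Y$ write
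\[
 \Mass_Y(u):=\int_Y dd^cu\wedge\omega^{m-1}.
\]
For $u=\ln|h|$ this is a constant multiple of the volume in $Y$ of the divisor of $h$. If $G$ is a nowhere vanishing holomorphic map to $\CC^k$ and $\theta$ is uniform on the unit sphere, then $\ln|G|-\EE_\theta\ln|\theta\cdot G|$ is constant. Hence
\begin{equation}\label{eq:crofton}
 dd^c\ln|G|=\EE_\theta[\operatorname{div}(\theta\cdot G)].
\end{equation}

The \emph{content} $\cH(Y)$ of $Y\subset\CC^m$ is the infimum of $\sum s_j^{2m-1}$ over countable covers of $Y$ by open balls of radii $s_j$. It is subadditive, and it vanishes on proper analytic subsets. The next lemma is classical; its last part is Cartan's estimate.

\begin{Lem}\label{lem:psh}
Let $U\subset\CC^m$ be a domain, $K\subset U$ compact, $U_0\Subset U$ nonempty and open, and $\eta>0$. There is a constant $C$ such that every psh function $u\le0$ on $U$ with $\sup_{U_0}u\ge-E$ satisfies:
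\begin{enumerate}
\item $\int_K|u|\le CE$.
\item $\Mass_K(u)\le CE$.
\item $\cH\{z\in K:u(z)<-CE\}\le\eta$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may take $E=1$. Part (1) is the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}. Part (2) follows from (1), for a larger compact set, by pairing $dd^cu$ with a cutoff function.

For (3), write $u$ near $K$ as the potential of a measure $\mu$ of bounded mass plus a harmonic function. The latter is bounded on $K$ by (1). By the Vitali covering lemma, the points $z$ with $\mu(B(z,s))>\lambda s^{2m-1}$ for some $s$ form a set of content $O(1/\lambda)$. At all other points of $K$ the potential is at least $-O(\lambda)$. Take $\lambda$ large.
\end{proof}

\begin{Def}[Bernstein index]
For a psh function $u\not\equiv-\infty$ near $\overline{B_2}$ we put
\[
 \cB(u):=\sup_{B_2}u-\sup_{B_1}u,\qquad \hat u:=u-\sup_{B_2}u.
\]
\end{Def}

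Let $Q\ne0$ be a polynomial of degree at most $D$ on $\CC^k$. The Bernstein--Walsh inequality states that
\begin{equation}\label{eq:BW}
 \max_{|v|\le ts}|Q(x+v)|\le t^D\max_{|v|\le s}|Q(x+v)|\qquad(t\ge1).
\end{equation}
Thus $\cB(\ln|Q|)\le D\ln2$. Since spherical means dominate ball means, Lemma~\ref{lem:psh}(1) gives a constant $a_k\ge0$ with
\begin{equation}\label{eq:mean}
 \max_{|v|\le1}\ln|Q(v)|\le\EE_{|v|=1}\ln|Q(v)|+a_kD.
\end{equation}

\subsection{Our setting}\label{sec:setting}

Put $R:=4\exp(2a_m)$ and $A:=\{z\in\CC^m:1\le|z|\le2R\}$. We fix maps $\gamma$ and $\phi$, holomorphic near $\overline{B_{4R}}$, with the following properties.
\begin{enumerate}
\item $\gamma$ takes values in $\CC^n$, has Zariski dense image, and has rank $m$ at a generic point.
\item $\phi$ takes values in $B_1$, and its Jacobian is not identically zero.
\item The coordinates of $\gamma\circ\phi$ are algebraic over $\CC(\gamma)$.
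\end{enumerate}
Theorem~\ref{thm:A} is reduced to this setting in \S\ref{sec:cors}. Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $\gamma,\phi$ and may change from line to line.

Let $Z\subset\CC^n\times\CC^n$ be the Zariski closure of the image of $(\gamma,\gamma\circ\phi)$, and let $p_1,p_2$ be its two projections. By (3), $Z$ is irreducible of dimension $n$. By (1) and (2), $\gamma\circ\phi$ has Zariski dense image, so $p_2$ is dominant. We fix an algebraic hypersurface $Z_0\subset\CC^n$ such that $p_2$ is a finite unramified covering over $\CC^n\setminus Z_0$.

\subsection{Projections and slices of varieties}

Let $V\subset\CC^n$ be a reduced algebraic variety of pure dimension $r<n$ and degree $D\ge1$. We write $\Gamma$ and $\Lambda$ for linear subspaces of $\CC^n$ of dimensions $n-r-1$ and $n-r$. Averages over them are taken with respect to the unitarily invariant probability measures.

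For generic $\Gamma$, the orthogonal projection $\pi_\Gamma$ onto $\Gamma^\perp$ is finite on $V$ and pushes $V$ forward to a divisor of degree $D$. Let $Q_{V,\Gamma}$ be an equation of this divisor, composed with $\pi_\Gamma$. It is a specialization of the Chow form of $V$, defined up to a scalar. If $e\in\Gamma^\perp$ is a generic unit vector and $\Lambda=\Gamma\oplus\CC e$, then $V$ is a $D$-sheeted branched covering of $\Lambda^\perp$. The polynomial $Q_{V,\Gamma}$ is then proportional to the norm
\begin{equation}\label{eq:norm}
 Q_{V,\Gamma,e}(x):=\prod_{y\in V\cap(x+\Lambda)}\langle y-x,e\rangle,
\end{equation}
where the points are taken with multiplicities. Restricting this formula to the line $x+\CC e$ shows that
\begin{equation}\label{eq:ord}
 \ord_xQ_{V,\Gamma}\ge\#\bigl(V\cap(x+\Gamma)\bigr).
\end{equation}

\begin{Def}[index of a variety]
The index of $V$ along $\gamma$ is
\[
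 \beta(V):=\EE_\Gamma\,\cB\bigl(\ln|Q_{V,\Gamma}\circ\gamma|\bigr).
\]
\end{Def}

If $V$ is a hypersurface with reduced equation $P$, then $\beta(V)=\cB(\ln|P\circ\gamma|)$.

\begin{Lem}\label{lem:lelong}
Let $r\ge1$ and $0<\dist(x,V)\le s$. Then
\[
 \EE_\Lambda\,\#\{y\in V\cap(x+\Lambda):|y-x|\le2s\}\ge4^{-r}.
\]
\end{Lem}

\begin{proof}
By Crofton's formula the left side is $\int_{V\cap B(x,2s)}(dd^c\ln|y-x|)^r$. Since $x\notin V$, the Lelong--Jensen formula identifies this integral with the volume of $V\cap B(x,2s)$ divided by the volume of a ball of radius $2s$ in $\CC^r$. The ball $B(x,2s)$ contains a ball of radius $s$ centered on $V$. By Lelong's inequality, the volume of $V$ in it is at least that of a ball of radius $s$ in $\CC^r$. For these three facts see \cite[Chapter III]{Dem}.
\end{proof}

\subsection{Tube norms}

\begin{Def}[tube norm]
For a polynomial $Q\ne0$, a point $x\in\CC^n$ and $\eps>0$, let
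\[
 G_{Q,\eps}(x):=\Bigl(\eps^{|\alpha|}\frac{\partial^\alpha Q(x)}{\alpha!}\Bigr)_{|\alpha|\le\deg Q},
 \qquad \|Q\|_{x,\eps}:=|G_{Q,\eps}(x)|.
\]
We write $\|Q\|_{\gamma,\eps}$ for the function $z\mapsto\|Q\|_{\gamma(z),\eps}$.
\end{Def}

The tube norm is positive and dominates $|Q(x)|$. We compare it with the slice potentials
\[
 v_{\Lambda,\eps}(x):=\sum_{y\in V\cap(x+\Lambda)}\tfrac12\ln(|y-x|^2+\eps^2),
 \qquad v_\eps:=\EE_\Lambda v_{\Lambda,\eps}.
\]
For generic $\Lambda$ the function $v_{\Lambda,\eps}$ is continuous and psh, being the trace of such a function under a branched covering. The next two lemmas are proved in \S\ref{sec:app}. Their constants depend only on $n$.

\begin{Lem}\label{lem:tube}
Let $\deg Q\le D$, where $D\ge1$.
\begin{enumerate}
\item The function $x\mapsto\ln\|Q\|_{x,\eps}$ is Lipschitz with constant $\sqrt nD/\eps$.
\item $\ln\|Q\|_{x,\eps}=\max_{|v|\le\eps}\ln|Q(x+v)|+O(D)$.
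\end{enumerate}
\end{Lem}

\begin{Lem}\label{lem:compare}
The function $v_\eps$ is locally bounded, and:
\begin{enumerate}
\item $\EE_{\Gamma,e}\ln\|Q_{V,\Gamma,e}\|_{x,\eps}=v_\eps(x)+O(D)$ for all $x$.
\item For $x\notin V$,
\[
 \EE_\Gamma\ln\frac{\|Q_{V,\Gamma}\|_{x,\eps}}{|Q_{V,\Gamma}(x)|}\le CD\ln\Bigl(2+\frac\eps{\dist(x,V)}\Bigr).
\]
\end{enumerate}
\end{Lem}

\section{Sketch of proof of the main theorem}

Theorem~\ref{thm:main} below bounds $\beta(V)$ by a power of $\deg V$, and Theorem~\ref{thm:A} comes from the case of hypersurfaces. Induction on the dimension of a variety, measured through its Chow form, goes back to Nesterenko's multiplicity estimates \cite{Nes}. Binyamini and Salant \cite{BS} run such an induction with maxima over a disc in place of orders at a point. They use the Bernstein index and Cartan's estimate to exchange maxima for averages, and we use this device as well.

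The quantity bounded in \cite{BS} is the proximity of a variety to the trajectory. Over $\CC$ no such bound can hold: the curve $(e^z,e^{\alpha z})$ is self-similar, and for Liouville $\alpha$ it is extremely close to invariant algebraic curves. We therefore leave the distance unestimated and work at its scale.
\begin{enumerate}
\item Let $\delta$ be the largest distance from $\gamma(\phi(z))$ to $V$ for $z\in A$, ignoring a set of small content. Take $\eps$ somewhat larger than $\delta$.
\item The correspondence $Z$ carries $V$ to a variety that stays within $O(\delta)$ of $\gamma(z)$ for most $z\in A$. A tube norm of radius $\eps$ is almost the same on $\gamma$ and on this variety.
\item Suppose that a tube norm has large index along $\gamma$. By a length--area argument, $\gamma$ has large intersection with the level sets of some polynomials. By Stokes' theorem, so do slices of the nearby variety. These level sets give varieties of smaller dimension and large index, which the induction excludes.
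\item At many points of $\gamma(B_1)$ the distance to $V$ exceeds $\delta/2$. There $|Q_{V,\Gamma}|$ is on average comparable to its tube norm, and this bounds $\beta(V)$.
\end{enumerate}

\section{A length--area estimate for the Bernstein index}

For a function of one variable, bounded valency implies a bounded Bernstein index; see \cite{Hay,RY}. We need a version for vector-valued functions of several variables that tolerates an exceptional set. The proof uses the classical length--area method.

\begin{Prop}\label{prop:LA}
There are constants $0<\eta<\cH(A)$ and $C$, depending only on $m$, with the following property. Let $G:B_{3R}\to\CC^k$ be holomorphic and not identically zero, and put $g_t:=\frac12\ln(|G|^2+e^{2t})$. Then for every Borel set $Y$ with $\cH(Y)\le\eta$,
\[
 \cB(\ln|G|)\le C+C\sup_{t\in\mathbb R}\Mass_{A\setminus Y}(g_t).
\]
\end{Prop}

\begin{proof}
Put $g=\ln|G|$, $t_1=\sup_{B_1}g$, $t_2=\sup_{B_2}g-\ln2$ and $\Omega=t_2-t_1$. We may assume that $\Omega\ge1$. By a line we mean a complex line through $0$, and we give the set of lines its invariant probability measure.

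\medskip\noindent\emph{Lines on which $g$ is large.}
Composing $G$ with a linear functional of norm one, we find a holomorphic function $h$ with $|h|\le|G|$ and $|h(z^*)|=2e^{t_2}$ for some $|z^*|\le2$. Write $h=\sum_{j\ge0}h_j$ with $h_j$ homogeneous of degree $j$. For some $j$ we have $|h_j(z^*)|\ge2^{-j}e^{t_2}$, so the maximum of $|h_j|$ on the unit sphere is at least $4^{-j}e^{t_2}$. By \eqref{eq:mean} and Markov's inequality, $|h_j|\ge R^{-j}e^{t_2}$ on at least half of that sphere. Cauchy's inequality now gives $\max_{l\cap\overline{B_R}}g\ge t_2$ for at least half of the lines $l$.

\medskip\noindent\emph{Paths avoiding $Y$.}
Cover $Y\cap A$ by balls meeting $A$, with radii $s_j$ satisfying $\sum s_j^{2m-1}\le2\eta$. A small ball of radius $s$ that meets $A$ meets a set of lines of measure $O(s^{2m-2})$. So if $\eta$ is small, then for all lines outside a set of measure $1/4$, the radii of the balls meeting the line sum to at most $1/10$.

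A set of lines of measure at least $1/4$ has both properties. On such a line $l$, at least half of the radial segments $1\le|z|\le2R$ avoid the balls. So do at least half of the circles $|z|=\rho$ with $R\le\rho\le2R$. The Lipschitz function
\[
 \tilde g:=\max(t_1,\min(g,t_2))
\]
equals $t_1$ on the unit circle of $l$. By the maximum principle it attains $t_2$ on each circle of radius $\rho\ge R$. Hence the integrals of $|\nabla\tilde g|$ over any one of these segments and any one of these circles sum to at least $\Omega$. Average over the segments, circles and lines, and apply the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{eq:energy}
 \Omega^2\le C\int_{A\setminus Y}|\nabla\tilde g|^2.
\end{equation}

\medskip\noindent\emph{Conclusion.}
We have $g_t=t+\sigma(g-t)$, where $\sigma(s)=\frac12\ln(1+e^{2s})$ is increasing and convex, and $\sigma''\ge c$ on $[-1,1]$. Where $G\neq0$ this gives $\Delta g_t\ge\sigma''(g-t)|\nabla g|^2$. Therefore
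\[
 \int_{t_1-1}^{t_2+1}\Delta g_t\,dt\ge c|\nabla\tilde g|^2
\]
almost everywhere. With \eqref{eq:energy} we obtain $\Omega^2\le C(\Omega+2)\sup_t\Mass_{A\setminus Y}(g_t)$, and the claim follows.
\end{proof}

From now on $\eta$ denotes the constant of Proposition~\ref{prop:LA}.

\section{Bounding tube norms by means of a nearby variety}

\subsection{A branch of the correspondence}

The set $\Sigma=(\gamma\circ\phi)^{-1}(Z_0)$ is a proper analytic subset of $B_{4R}$. We fix an open set $U_\Sigma\supset\Sigma$ with $\cH(U_\Sigma)\le\eta/2$, and put
\[
 A_0:=A\setminus U_\Sigma.
\]
Then $A_0$ is compact and $\cH(A_0)>\eta/2$. Fix an open set $U_1$ with $A_0\subset U_1\Subset B_{3R}\setminus\Sigma$. Fix also a smooth function $0\le\zeta\le1$, compactly supported in $U_1$ and equal to $1$ on $A_0$.

Choose $\delta_0>0$ so that the balls $B(\gamma(\phi(z)),7\delta_0)$ miss $Z_0$ for $z\in\overline{U_1}$. Over each of them, $p_2$ has a unique holomorphic section through $(\gamma(z),\gamma(\phi(z)))$. The first components of these sections define a holomorphic map
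\[
 \Theta:U_1\times\{w\in\CC^n:|w|<6\delta_0\}\to\CC^n
\]
with $\Theta(z,0)=\gamma(z)$. By construction and by compactness,
\begin{equation}\label{eq:theta}
 \bigl(\Theta(z,w),\,\gamma(\phi(z))+w\bigr)\in Z,\qquad|\Theta(z,w)-\gamma(z)|\le C|w|.
\end{equation}
None of these choices involves a variety $V$.

\subsection{The estimate}

For a variety $V$ and $s>0$ we put
\[
 T_V(s):=\{z\in A_0:\dist(\gamma(\phi(z)),V)>s\}.
\]

\begin{Prop}\label{prop:shadow}
Let $V$ have pure dimension $r$, where $1\le r<n$, and degree $D$. Suppose that:
\begin{enumerate}
\item $\beta(W)\le E$ for every variety $W$ of pure dimension $r-1$ and degree at most $D^2\deg Z$.
\item $0<\delta\le\delta_0$ and $\cH(T_V(2\delta))\le\eta/2$.
\end{enumerate}
Put $M:=\EE_\Lambda\Mass_{B_{3R}}(v_{\Lambda,\delta}\circ\gamma\circ\phi)$. Then for every $\eps>0$ and every polynomial $Q\ne0$ of degree at most $D$,
\[
 \cB\bigl(\ln\|Q\|_{\gamma,\eps}\bigr)\le C\Bigl(1+E+\frac{D\delta}\eps(D+M)\Bigr).
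\]
\end{Prop}

\begin{proof}
Write $G=G_{Q,\eps}$ and $\psi_t=\frac12\ln(|G|^2+e^{2t})$. The function $\psi_t$ is smooth and psh on $\CC^n$. By Lemma~\ref{lem:tube} it is Lipschitz with constant $\sqrt nD/\eps$. Let $\chi(w)=\chi_0(w/\delta)$, where $0\le\chi_0\le1$ is a fixed smooth function equal to $1$ for $|w|\le4$ and to $0$ for $|w|\ge5$.

For generic $\Lambda$ consider
\[
 X_\Lambda:=\{(z,w)\in B_{4R}\times\Lambda:\gamma(\phi(z))+w\in V\}.
\]
This is a pullback of the branched covering $V\to\Lambda^\perp$. Since $\gamma\circ\phi$ has Zariski dense image, $X_\Lambda$ is a $D$-sheeted branched covering of $B_{4R}$, unramified outside a proper analytic subset. Integration over $X_\Lambda$ is a closed positive current, and smooth forms may be integrated over the unramified part $X_\Lambda^\circ$ alone. We compare
\begin{align*}
 I_0(t)&:=\EE_\Lambda\int_{X_\Lambda}\zeta(z)\chi(w)\;dd^c(\psi_t\circ\gamma)\wedge\omega^{m-1},\\
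 I_1(t)&:=\EE_\Lambda\int_{X_\Lambda}\zeta(z)\chi(w)\;dd^c(\psi_t\circ\Theta)\wedge\omega^{m-1}.
\end{align*}

\medskip\noindent\emph{Lower bound for $I_0$.}
For almost every $z\in A_0\setminus T_V(2\delta)$ we have
\[
 0<\dist(\gamma(\phi(z)),V)\le2\delta.
\]
By Lemma~\ref{lem:lelong}, the sum of $\chi$ over the fiber of $X_\Lambda$ above such a $z$ has average at least $4^{-r}$. Thus $I_0(t)\ge4^{-r}\Mass_{A\setminus Y}(\psi_t\circ\gamma)$, where $Y=U_\Sigma\cup T_V(2\delta)$. Since $\cH(Y)\le\eta$, Proposition~\ref{prop:LA} applied to $G\circ\gamma$ gives
\begin{equation}\label{eq:I0}
 \cB\bigl(\ln\|Q\|_{\gamma,\eps}\bigr)\le C+C\sup_tI_0(t).
\end{equation}

\medskip\noindent\emph{Upper bound for $I_1$.}
Fix $t$ and put $P_\theta:=\theta\cdot(G,e^t)$, a polynomial of degree at most $D$. Let $X_{\Lambda,\theta}$ be the divisor of $P_\theta\circ\Theta$ on the part of $X_\Lambda^\circ$ where $\Theta$ is defined. By Sard's theorem, applied by varying the constant term, it is reduced for almost every $\theta$. By \eqref{eq:crofton},
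\[
 I_1(t)=\EE_\theta\EE_\Lambda\int_{X_{\Lambda,\theta}}\zeta\chi\,\omega^{m-1}.
\]

The set $\tilde V=p_2^{-1}(V\setminus Z_0)\subset Z$ has pure dimension $r$. Its closure is a union of components of $Z\cap(\CC^n\times V)$, so it has degree at most $D\deg Z$ by B\'ezout's inequality. For almost every $\theta$, the polynomial $P_\theta\circ p_1$ vanishes identically on no component of $\tilde V$. Hence
\[
 W_\theta:=\overline{p_2\bigl(\tilde V\cap\{P_\theta\circ p_1=0\}\bigr)}
\]
is empty, or has pure dimension $r-1$ and degree at most $D^2\deg Z$. Note that $W_\theta$ does not depend on $\Lambda$.

If $(z,w)\in X_{\Lambda,\theta}$, then $\gamma(\phi(z))+w\in W_\theta$ by \eqref{eq:theta}. In particular an empty $W_\theta$ contributes nothing. Otherwise $\Lambda$ has the dimension required to define $Q_{W_\theta,\Lambda}$. By \eqref{eq:ord}, the number of points of $X_{\Lambda,\theta}$ above $z$ is at most the order at $z$ of $Q_{W_\theta,\Lambda}\circ\gamma\circ\phi$. Since $X_\Lambda^\circ\to B_{4R}$ is a local biholomorphism, it follows that
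\[
 \int_{X_{\Lambda,\theta}}\zeta\chi\,\omega^{m-1}\le\Mass_{B_{3R}}(u\circ\phi),
 \qquad u:=\ln|Q_{W_\theta,\Lambda}\circ\gamma|.
\]
The set $\phi(B_1)\subset B_1$ has nonempty interior, so Lemma~\ref{lem:psh}(1) gives $\sup_{B_1}\hat u\circ\phi\ge-C\cB(u)$. Also $\hat u\circ\phi\le0$ on $B_{4R}$. By Lemma~\ref{lem:psh}(2) the mass above is at most $C\cB(u)$. Averaging first over $\Lambda$ and then over $\theta$, we get from assumption (1) that
\begin{equation}\label{eq:I1}
 I_1(t)\le CE.
\end{equation}

\medskip\noindent\emph{Comparison.}
By Stokes' theorem,
\[
 I_1(t)-I_0(t)=\EE_\Lambda\int_{X_\Lambda}(\psi_t\circ\Theta-\psi_t\circ\gamma)\;dd^c(\zeta\chi)\wedge\omega^{m-1}.
\]
On the support of $\zeta\chi$ we have $|w|\le5\delta$. So $|\psi_t\circ\Theta-\psi_t\circ\gamma|\le CD\delta/\eps$ there, by \eqref{eq:theta}. We also have the inequality of $(1,1)$-forms
\[
 \pm dd^c(\zeta\chi)\le C\bigl(\omega+dd^c\tfrac12\ln(|w|^2+\delta^2)\bigr).
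\]
For $\delta=1$ it holds because the right side is strictly positive and the left side has compact support. The general case follows, with the same constant, by rescaling $w$.

Wedge the two forms on the right with $\omega^{m-1}$ and integrate over the part of $X_\Lambda^\circ$ above $B_{3R}$. The first gives at most $CD$. The second gives at most $\Mass_{B_{3R}}(v_{\Lambda,\delta}\circ\gamma\circ\phi)$. Therefore
\begin{equation}\label{eq:I01}
 |I_1(t)-I_0(t)|\le C\frac{D\delta}\eps(D+M).
\end{equation}
The proposition follows from \eqref{eq:I0}, \eqref{eq:I1} and \eqref{eq:I01}.
\end{proof}

\section{The main theorem}

\subsection{Statement of the main theorem}

\begin{Theo}\label{thm:main}
Let $\gamma,\phi$ be as in \S\ref{sec:setting}. Every variety $V\subset\CC^n$ of pure dimension $r$, where $m-1\le r\le n-1$, satisfies
\[
 \beta(V)\le C\cdot(\deg V)^{2^{r-m+1}}.
\]
\end{Theo}

\subsection{Corollaries}\label{sec:cors}

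We first derive the results of the introduction from Theorem~\ref{thm:main}.

\begin{Cor}\label{cor:index}
Every polynomial $P$ of degree $d\ge1$ on $\CC^n$ satisfies
\[
 \cB(\ln|P\circ\gamma|)\le C\cdot d^{\,2^{n-m}}.
\]
\end{Cor}

\begin{proof}
Write $P=\prod P_j$ with $P_j$ irreducible, and put $u_j=\ln|P_j\circ\gamma|$. We average as in the product estimate of \cite{BS}. The function $\sum\hat u_j$ is nonpositive on $B_2$. By Lemma~\ref{lem:psh}(1) its mean over $B_1$ is at least $-C\sum\cB(u_j)$. Hence $\cB(\sum u_j)\le C\sum\cB(u_j)$. Now apply Theorem~\ref{thm:main} to the hypersurfaces $\{P_j=0\}$ and use $\sum\deg P_j=d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $n=\kappa$ and let $\gamma$ be a transcendence basis of $\CC(f)$ chosen among the $f_i$. It has rank $m$ at a generic point, because the other $f_i$ are algebraic over it. Choose coordinates centered at $p$ in which $f$ is holomorphic near $\overline{B_{4R}}$. Let $U\Subset S$ be a domain containing $K\cup\overline{B_{4R}}$.

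Composition with $\phi$ is an endomorphism of the field of meromorphic functions on $S$, and it preserves the algebraic closure of $\CC(f)$ in that field. So we may replace $\phi$ by an iterate and assume that $\phi(U)\subset B_1$. We are then in the setting of \S\ref{sec:setting}.

The coordinates of $\tilde\gamma:=\gamma\circ\phi$ are holomorphic on $U$, algebraically independent, and algebraic over $\CC(f)$. Hence $\CC(\tilde\gamma,f)$ is a finite extension of $\CC(\tilde\gamma)$. Fix a polynomial $b\ne0$ such that all $b(\tilde\gamma)f_i$ are integral over $\CC[\tilde\gamma]$.

Let $\deg P\le d$ and $P\circ f\not\equiv0$. The function $h=b(\tilde\gamma)^dP(f)$ is integral over $\CC[\tilde\gamma]$, so its norm is $\tilde P(\tilde\gamma)$ for a polynomial $\tilde P\ne0$. The conjugates of the $b(\tilde\gamma)f_i$ are algebraic functions of polynomial growth on $\CC^n$. Hence $\deg\tilde P\le Cd$, where constants may now depend on $f$ and $K$.

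Both $h$ and $\tilde P(\tilde\gamma)/h$ are meromorphic and integral over $\CC[\tilde\gamma]$, so they are holomorphic on $U$. On $U$, the zero divisor of $P\circ f$ is therefore bounded by the divisor of $\tilde P\circ\gamma\circ\phi$.

Let $u=\ln|\tilde P\circ\gamma|$ and $E=d^{\,2^{\kappa-m}}$. By Corollary~\ref{cor:index}, $\cB(u)\le CE$. Cover $K$ by finitely many balls $U_0$, each relatively compact in a chart contained in $U$. Each $\phi(U_0)$ has nonempty interior, so $\sup_{U_0}\hat u\circ\phi\ge-CE$ by Lemma~\ref{lem:psh}(1). By Lemma~\ref{lem:psh}(2), the divisor of $\tilde P\circ\gamma\circ\phi$ has volume at most $CE$ in $U_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
We may assume that $G:=P\circ f\not\equiv0$. Put $E=d^{\,2^{\kappa-m}}$, and take any chart of $S$ containing $\overline{B_{3R}}$. By \eqref{eq:crofton}, $dd^c\frac12\ln(|G|^2+e^{2t})$ is an average of divisors of polynomials in $f$ of degree at most $d$. Theorem~\ref{thm:A} and Proposition~\ref{prop:LA} with $Y=\emptyset$ give $\cB(\ln|G|)\le CE$ in this chart. By Lemma~\ref{lem:psh}(1), for each nonempty open $U'\subset B_2$ we have
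\[
 \sup_{B_2}\ln|G|\le\sup_{U'}\ln|G|+C_{U'}E.
\]
Cover $K$ by finitely many such balls $B_2$, and join each to $U$ by a finite chain of overlapping ones. Adding the inequalities along the chains proves the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
We use the following case of \cite[Proposition 2]{Mas}. Let $f_1,f_2$ be holomorphic near the disc $|z|\le2$ and bounded on it by $M$. Consider a finite set of points with $|z|\le1/4$ that satisfy the degree and height conditions of the corollary. If $d\ge\sqrt{8k}$ and
\[
 2^d>(4d)^{96k^2/d}(M+1)^{16k}H^{48k^2},
\]
then $P(f_1,f_2)$ vanishes on this set for some polynomial $P\ne0$ of degree at most $d$.

Cover $K$ by finitely many discs $|z|\le1/4$ in suitable charts. In each we may take $d=O(k^2\ln H)$. Since $f_1,f_2$ are algebraically independent, $P(f_1,f_2)\not\equiv0$, and Theorem~\ref{thm:A} bounds the number of its zeroes in $K$.
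\end{proof}

\section{Proof of the main theorem}

\subsection{Outline of the induction}

We construct, by induction on $r$, constants $c_r$ such that
\begin{equation}\label{eq:ind}
 \beta(V)\le c_rD^{2^{r-m+1}}
\end{equation}
for all $V$ of pure dimension $r$ and degree $D$. The base case $r=m-1$ does not use $\phi$. The step from $r-1$ to $r$ rests on Proposition~\ref{prop:shadow}.

\subsection{Base case: \texorpdfstring{$r=m-1$}{r=m-1}}

Here $\dim\Gamma^\perp=m$. Fix $z_0\in B_1$ at which $d\gamma$ is injective, and let $s_\Gamma$ be the least singular value of $\pi_\Gamma\circ d\gamma(z_0)$. The first and second derivatives of $\pi_\Gamma\circ\gamma$ are bounded on $B_2$, uniformly in $\Gamma$. By the inverse function theorem, $\pi_\Gamma(\gamma(B_1))$ contains the ball of radius $cs_\Gamma^2$ about $\pi_\Gamma(\gamma(z_0))$. The set $\pi_\Gamma(\gamma(B_2))$ lies in the concentric ball of radius $C$. Since $Q_{V,\Gamma}$ factors through $\pi_\Gamma$, inequality \eqref{eq:BW} gives
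\[
 \cB\bigl(\ln|Q_{V,\Gamma}\circ\gamma|\bigr)\le D\ln(C/s_\Gamma^2).
\]
Now $s_\Gamma^2\ge c|\det(\pi_\Gamma\circ d\gamma(z_0))|^2$. The right side is a nonzero real analytic function on the Grassmannian, so its logarithm is integrable. Averaging over $\Gamma$ gives $\beta(V)\le CD$.

\subsection{The induction step: \texorpdfstring{$m\le r\le n-1$}{m <= r <= n-1}}

By \eqref{eq:ind} in dimension $r-1$, assumption (1) of Proposition~\ref{prop:shadow} holds with
\[
 E:=c_{r-1}(D^2\deg Z)^{2^{r-m}}\le CD^{2^{r-m+1}}.
\]

\subsubsection{Choosing the scale}

Define
\[
 \delta:=\inf\{s>0:\cH(T_V(s))\le\eta/2\}.
\]
This is finite, because $T_V(s)$ is empty for large $s$. To see that it is positive, note that $(\gamma\circ\phi)^{-1}(V)$ is a proper analytic subset. It thus has an open neighborhood of content less than $\cH(A_0)-\eta/2$. The rest of $A_0$ is compact and has content greater than $\eta/2$, and on it the distance from $\gamma\circ\phi$ to $V$ has a positive minimum. Hence $\delta>0$, and
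\begin{equation}\label{eq:scale}
 \cH(T_V(2\delta))\le\eta/2<\cH(T_V(\delta/2)).
\end{equation}

Put $\eps:=\lambda D\delta$, where $\lambda\ge1$ is a constant to be chosen. Define
\[
 u_\Gamma:=\ln\|Q_{V,\Gamma}\|_{\gamma,\eps},\qquad
 \Omega:=\sup_\Gamma\cB(u_\Gamma),\qquad
 \Psi:=\EE_\Gamma\hat u_\Gamma.
\]
By Lemma~\ref{lem:tube}(1), $\Omega\le CD/\eps<\infty$, and $\Psi$ is a continuous nonpositive psh function on $B_2$. Applying Lemma~\ref{lem:psh}(1) to each $\hat u_\Gamma$ gives $\int_{B_1}|\Psi|\le C\Omega$. Since $\phi(B_1)\subset B_1$ has nonempty interior,
\begin{equation}\label{eq:Psi}
 \Psi\circ\phi\le0\text{ on }B_{4R},\qquad\sup_{B_1}\Psi\circ\phi\ge-C\Omega.
\end{equation}

\subsubsection{Main ingredient}

\begin{Lem}\label{lem:omega}
For a suitable $\lambda$, depending only on $\gamma$ and $\phi$, we have $\Omega\le C(E+D\ln2D)$.
\end{Lem}

\begin{proof}
If $\delta>\delta_0$, then $\Omega\le CD/\eps\le C$. Assume therefore that $\delta\le\delta_0$. By \eqref{eq:scale}, Proposition~\ref{prop:shadow} applies to every $Q_{V,\Gamma}$ and gives
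\begin{equation}\label{eq:self}
 \Omega\le C\bigl(1+E+\lambda^{-1}(D+M)\bigr).
\end{equation}

We now bound $M$ in terms of $\Omega$ itself. Directly from the definition, $|v_\eps-v_\delta|\le D\ln(\eps/\delta)$. The function $\hat u_\Gamma$ does not depend on the normalization of $Q_{V,\Gamma}$. So Lemma~\ref{lem:compare}(1) provides a real number $a$ such that
\[
 |v_\delta\circ\gamma-a-\Psi|\le CD\ln(2\lambda D)\quad\text{on }B_2.
\]
Let $\zeta_1\ge0$ be a fixed smooth function, compactly supported in $B_{4R}$ and equal to $1$ on $B_{3R}$. Integration by parts and Fubini's theorem give
\[
 M\le\int(v_\delta\circ\gamma\circ\phi-a)\;dd^c\zeta_1\wedge\omega^{m-1}.
\]
By \eqref{eq:Psi} and Lemma~\ref{lem:psh}(1), the integral of $|\Psi\circ\phi|$ over the support of $\zeta_1$ is at most $C\Omega$. Hence $M\le C(\Omega+D\ln(2\lambda D))$.

Substituting in \eqref{eq:self}, we find
\[
 \Omega\le C_1\bigl(1+E+\lambda^{-1}\Omega+D\ln(2\lambda D)\bigr),
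\]
where $C_1\ge1$ does not depend on $\lambda$. Take $\lambda=2C_1$ and absorb the term $\Omega/2$ into the left side, which is finite.
\end{proof}

\subsubsection{Establishing this case}

By \eqref{eq:Psi} and Lemma~\ref{lem:psh}(3), we have $\Psi\circ\phi\ge-C\Omega$ on $A$ outside a set of content at most $\eta/2$. By \eqref{eq:scale}, this inequality holds at some $z\in T_V(\delta/2)$. Put $z'=\phi(z)$ and $x=\gamma(z')$. Then
\[
 z'\in B_1,\qquad\Psi(z')\ge-C\Omega,\qquad\dist(x,V)>\delta/2.
\]
Since $\ln|Q_{V,\Gamma}\circ\gamma|\le u_\Gamma$ and $z'\in B_1$,
\[
 \cB\bigl(\ln|Q_{V,\Gamma}\circ\gamma|\bigr)
 \le\sup_{B_2}u_\Gamma-\ln|Q_{V,\Gamma}(x)|
 =-\hat u_\Gamma(z')+\ln\frac{\|Q_{V,\Gamma}\|_{x,\eps}}{|Q_{V,\Gamma}(x)|}.
\]
Average over $\Gamma$, and apply Lemma~\ref{lem:compare}(2) and then Lemma~\ref{lem:omega}. This yields
\[
 \beta(V)\le C\Omega+CD\ln(2+2\lambda D)\le C(E+D\ln2D).
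\]
Since $2^{r-m+1}\ge2$, the right side is at most $CD^{2^{r-m+1}}$. This is \eqref{eq:ind} in dimension $r$, and Theorem~\ref{thm:main} is proved.\qed

\section{Appendix: calculations for tube norms}\label{sec:app}

\subsection{A single polynomial}

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
Write $G=G_{Q,\eps}$. The entry of $\partial_iG$ with index $\alpha$ is $(\alpha_i+1)/\eps$ times the entry of $G$ whose index is $\alpha$ with $\alpha_i$ increased by one. It vanishes if $|\alpha|\ge D$. Hence $|\partial_iG|\le(D/\eps)|G|$, which gives (1).

By Parseval's identity, $\|Q\|_{x,\eps}$ is the $L^2$ mean of $Q(x+v)$ over the torus $|v_1|=\dots=|v_n|=\eps$. This torus lies in the ball $|v|\le\sqrt n\,\eps$, so \eqref{eq:BW} gives
\[
 \|Q\|_{x,\eps}\le n^{D/2}\max_{|v|\le\eps}|Q(x+v)|.
\]
Conversely, for $|v|\le\eps$, Taylor's formula and the Cauchy--Schwarz inequality give $|Q(x+v)|\le\binom{n+D}n^{1/2}\|Q\|_{x,\eps}$. This proves (2).
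\end{proof}

\subsection{Averaging over projections}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Fix $x$. The function $\Lambda\mapsto\exp(2v_{\Lambda,\eps}(x))$ is semialgebraic, is defined almost everywhere on the Grassmannian, and is at least $\eps^{2D}$. By the \L ojasiewicz inequality its logarithm is integrable. So $v_\eps(x)$ is finite.

By \eqref{eq:norm} and Jensen's formula,
\[
 J(\Gamma,e):=\EE_{|\tau|=\eps}\ln|Q_{V,\Gamma,e}(x+\tau e)|
 =\sum_{y\in V\cap(x+\Lambda)}\ln\max\bigl(|\langle y-x,e\rangle|,\eps\bigr),
\]
where $\Lambda=\Gamma\oplus\CC e$. We average this quantity in two ways.

First fix $\Gamma$. The difference
\[
 \ln\|Q_{V,\Gamma,e}\|_{x,\eps}-J(\Gamma,e)
\]
is unchanged if $Q_{V,\Gamma,e}$ is replaced by $Q_{V,\Gamma}$ in both terms. By Lemma~\ref{lem:tube}(2) it is at least $-CD$. Since $Q_{V,\Gamma}$ is constant along $\Gamma$, its maximum on the ball of radius $\eps$ about $x$ is attained on $x+\Gamma^\perp$. By Lemma~\ref{lem:tube}(2) and \eqref{eq:mean} in $\Gamma^\perp$, the average of the difference over $e$ is at most $CD$.

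Next fix $\Lambda$. By unitary invariance $e$ is then uniform on the unit sphere of $\Lambda$. For nonzero $w\in\Lambda$ we have $|\langle w,e\rangle|\le|w|$ and
\begin{equation}\label{eq:logmean}
 \EE_e\ln|\langle w,e\rangle|=\ln|w|+O(1).
\end{equation}
Hence $\EE_e\ln\max(|\langle w,e\rangle|,\eps)=\frac12\ln(|w|^2+\eps^2)+O(1)$ for all $w\in\Lambda$. Summing over $w=y-x$ gives $\EE_{\Gamma,e}J=v_\eps(x)+O(D)$, which proves (1). Together with Lemma~\ref{lem:tube}(1), it also shows that $v_\eps$ is locally bounded.

For (2), equations \eqref{eq:norm} and \eqref{eq:logmean} give
\[
 \EE_{\Gamma,e}\ln|Q_{V,\Gamma,e}(x)|=\EE_\Lambda\sum_{y\in V\cap(x+\Lambda)}\ln|y-x|+O(D).
\]
Subtract this from (1). Each of the $D$ resulting terms satisfies
\[
 \tfrac12\ln(|y-x|^2+\eps^2)-\ln|y-x|\le\ln\Bigl(1+\frac\eps{\dist(x,V)}\Bigr),
\]
and (2) follows.
\end{proof}

\end{document}
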